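\documentclass[11pt]{amsart}
\title{Chern Numbers of Ample Bundles and Realizable Classes in Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{problem}[lemma]{Problem}
\newtheorem{question}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ctop}{c_{\mathrm{top}}}

\begin{document}

\begin{abstract}
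By a theorem of Fulton and Lazarsfeld, the Chern numbers of ample vector bundles and of globally generated vector bundles obey the same linear inequalities. We show that they do not obey the same quadratic inequalities, and that the discrepancy is unbounded. As a consequence, there are cohomology classes in Grassmannians that come from ample bundles, and so pass all the Hodge--Riemann tests of Coskun and Ross, but are not limits of multiples of classes of irreducible subvarieties. The main step is to show that the reverse Khovanskii--Teissier inequality fails against the top Chern class of an ample bundle. We also realize the non-Pappus and non-Desargues matroids by top Chern classes of nef bundles.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be a vector bundle of rank $k$ on an irreducible complex projective variety $X$ of dimension $r$. For a partition $\lambda$ of $r$, let $s_\lambda(E)$ be the Schur polynomial of $\lambda$ in the Chern roots of $E$, so that $s_{1^r}(E)=c_r(E)$, and put $s_\lambda[E]=\int_X s_\lambda(E)$. For $n\geq k+r$, the Chern numbers of $E$ are recorded by the class
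$$\nu(E)=\sum_{|\lambda|=r}s_\lambda[E]\,\sigma^\lambda$$
in the Grassmannian $G(k,n)$, where $\sigma^\lambda$ is the $r$-dimensional Schubert class dual to $\sigma_\lambda$.

A class is \emph{realizable over $\QQ$} if it is a positive rational multiple of the class of an irreducible subvariety \cite{CR,HHMWW}. Up to scaling, the realizable classes are exactly the nonzero classes $\nu(E)$ with $E$ globally generated. Coskun and Ross \cite{CR} classify them in $G(2,n)$, and in dimension and codimension at most $3$. Their obstructions are nonnegativity and the Hodge index theorem, and they ask whether there are others \cite[Question 1.7]{CR}.

Both obstructions persist when $E$ is ample and has no sections at all. This follows from the theorems of Fulton and Lazarsfeld \cite{FL} and of Ross and Toma \cite{RT1,RT2}. Schur classes of ample bundles also satisfy Hodge--Riemann relations in higher degrees \cite{LS,LZ}. Whether positivity theorems of this kind can ever describe the realizable classes therefore depends on the following problem.

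\begin{problem}\label{problem}
Let $E$ be an ample vector bundle. Is $\nu(E)$ a limit of classes that are realizable over $\QQ$? Equivalently, can the Chern numbers of $E$ be approximated, up to a common factor, by those of globally generated bundles on irreducible varieties?
\end{problem}

The answer is yes in rank $2$ (Corollary \ref{cor-ranktwo}). We show that it is no in general.

\begin{theorem}[Theorem \ref{thm-gg} and Theorem \ref{thm-main}]\label{thm-intro}
Every globally generated vector bundle on an irreducible projective variety of dimension $15$ satisfies
$$s_{7,2,1^6}[E]\cdot s_{4,4,2,1^5}[E]\ \leq\ 3\, s_{6,2,2,1^5}[E]\cdot s_{5,4,1^6}[E].$$
There is an ample vector bundle of rank $8$ on a smooth projective variety of dimension $15$ that violates this inequality.
\end{theorem}

This is the first of a sequence of inequalities, which ample bundles violate by a factor that grows exponentially with the dimension.

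\begin{theorem}[Corollaries \ref{cor-all} and \ref{cor-unbounded}]\label{thm-intro2}
\leavevmode
\begin{enumerate}
\item For all $k\geq 8$ and $r\geq 15$, there is an ample bundle $E$ of rank $k$ on a smooth projective $r$-fold such that $\nu(E)$ is not a limit of classes realizable over $\QQ$. This class satisfies all the conditions in \cite[Question 1.7]{CR}, so that question has a negative answer.
\item For every $R>1$, there is an ample bundle $E$ such that no class realizable over $\QQ$ has all its Schubert coefficients within a factor $R$ of those of $\nu(E)$.
\end{enumerate}
\end{theorem}

In particular, no list of conditions that holds for all ample bundles, finite or infinite, characterizes the realizable classes or their closure.

The source of these examples is a top Chern class that behaves unlike any irreducible subvariety. Nef divisors on an irreducible threefold satisfy the reverse Khovanskii--Teissier inequality $(A^3)(B^2C)\leq 3(A^2C)(AB^2)$.

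\begin{theorem}[Theorem \ref{thm-eightfold} and Corollary \ref{cor-ctop}]\label{thm-intro3}
There are a smooth projective eightfold, an ample bundle $Q$ of rank $5$, and nef divisors $A,B,C$ with
$$(c_5(Q)A^3)\,(c_5(Q)B^2C)\ >\ 3\,(c_5(Q)A^2C)\,(c_5(Q)AB^2).$$
\end{theorem}

For nef bundles, even the pattern of vanishing intersection numbers can be one that no subvariety has.

\begin{theorem}[Theorem \ref{thm-matroid}]\label{thm-intro4}
Let $M$ be the non-Pappus or the non-Desargues matroid. There are a smooth projective variety $Z$, a nef bundle $Q$ on $Z$, and morphisms $Z\to\PP^1$ indexed by the elements of $M$, with fiber classes $F_i$, such that $\int_Z\ctop(Q)F_iF_jF_k$ is $1$ if $\{i,j,k\}$ is a basis of $M$ and $0$ otherwise.
\end{theorem}

\subsection*{Comparison with Other Works}

The linear inequalities among the Chern numbers of nef bundles were determined in \cite{FL}, following Bloch and Gieseker \cite{BG}, and they agree with those for globally generated bundles. Nonlinear inequalities for nef bundles are proved in \cite{RT1,RT2,LS,LZ}. To our knowledge, no homogeneous inequality separating the two kinds of bundle was known. The recent counterexamples to Griffiths' conjecture \cite{DX,OA} separate ampleness from Hermitian positivity by obstructions of a differential-geometric nature. We do not use them.

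The reverse Khovanskii--Teissier inequality originates in the work of Siu, Xiao and Popovici, and was proved in the form we need by Lehmann and Xiao \cite{LX} and by Jiang and Li \cite{JL}. See \cite{HMWX} for generalizations. The idea of using it as an obstruction beyond the Hodge index theorem is due to Huh \cite[Example 14]{Huh}, who wrote down a Lorentzian cubic that is not a volume polynomial. What is new here is that such a cubic arises from an ample bundle. Schur classes of sums of semiample line bundles do give volume polynomials \cite{GHMSW}. Hu and Xiao \cite{HX} prove the inequality with a larger constant for all Lorentzian polynomials, and expect the optimal constant for Schur polynomials in K\"ahler classes. Theorem \ref{thm-intro3} shows that neither statement, with the optimal constant in the second, extends to arbitrary ample bundles.

\subsection*{Questions and Further Directions}

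We do not determine the set of Chern numbers of ample bundles, and our examples are unlikely to be the smallest ones.

\begin{question}
Does Problem \ref{problem} have a negative answer in rank $3$? What is the answer for Griffiths positive bundles?
\end{question}

By \cite{HX,RT2}, the inequality $(A^3)(B^2C)\leq c\,(A^2C)(AB^2)$ holds against top Chern classes of nef bundles with $c=4$. Our example only shows that the best constant is at least $3\cdot\frac{1921}{1920}$.

\begin{question}
Is the best constant $4$? More generally, is every Lorentzian cubic a limit of multiples of polynomials $\int\ctop(Q)(\sum x_iD_i)^3$ with $Q$ and the $D_i$ nef?
\end{question}

\section{Preliminaries}

We work over $\CC$. Varieties are irreducible and projective. We write $P(E)$ for the bundle of lines in $E$, and we usually omit pullbacks from the notation. Pullbacks, quotients, extensions and tensor products of nef bundles are nef. Nefness can be tested on normalizations of curves, and a bundle on a smooth curve that is generically generated by its sections is nef. For these facts see \cite[Chapter 6]{Laz}.

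Let $\cS$ and $\cQ$ be the universal subbundle and quotient bundle on $G(k,n)$. Given a complete flag $F_\bullet$, the Schubert variety
$$\Sigma_\lambda=\{W \mid \dim (W\cap F_{n-k+i-\lambda_i})\geq i\ \text{ for } 1\leq i\leq k\}$$
has class $\sigma_\lambda=s_\lambda(\cS^*)=s_{\lambda^T}(\cQ)$. We put $\sigma^\lambda=\sigma_{\lambda^c}$, where $\lambda^c$ is the complement of $\lambda$ in the $k\times(n-k)$ rectangle. For a sequence $\alpha$ of nonnegative integers, $\mu+\alpha$ denotes the componentwise sum. Adding a trivial summand to a bundle does not change its Schur classes.

We will use two known theorems.

\begin{theorem}[\cite{BG,FL,RT1,RT2}]\label{thm-RT}
Let $Q$ be a nef bundle of rank $e$ on a smooth variety $W$ of dimension $e+2$. The form $(D,D')\mapsto\int_Wc_e(Q)DD'$ on divisor classes has at most one positive eigenvalue, and it is nonnegative on pairs of nef classes.
\end{theorem}

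\begin{theorem}[\cite{LX,JL}]\label{thm-rKT}
Let $A,B,C$ be nef divisors on a variety of dimension $d$, and let $0<j<d$. Then
\begin{equation}\label{eq-rKT}
(A^d)\,(B^{d-j}C^j)\ \leq\ \binom dj\,(A^{d-j}C^j)\,(A^jB^{d-j}).
\end{equation}
\end{theorem}

The following standard lemma lets us pass from nef bundles to ample bundles.

\begin{lemma}\label{lem-ample}
Let $E$ be a nef bundle on a smooth variety $Y$. There are finite covers $g_N:Y_N\to Y$ with $Y_N$ smooth, and ample bundles $E_N$ on $Y_N$ of the same rank as $E$, such that
$$\lim_{N\to\infty}\frac{1}{\deg g_N}\,g_{N*}s_\lambda(E_N)=s_\lambda(E)\quad\text{for all }\lambda.$$
\end{lemma}

\begin{proof}
Fix an ample divisor $\Theta$ on $Y$. By \cite[Theorem 4.1.10]{Laz}, there is a smooth finite cover $g_N$ with a divisor $\Theta_N$ such that $g_N^*\Theta\sim N\Theta_N$. Then $E_N=g_N^*E\otimes\OO(\Theta_N)$ is ample, and its Chern roots are those of $E$ shifted by $\Theta/N$.
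\end{proof}

\section{Obstructions to realizability}

In this section, we derive two kinds of conditions on $\nu(E)$. The first holds for all nef bundles. The second requires global generation. Throughout, $E$ has rank $k$, the variety $X$ has dimension $r$, and $n\geq k+r$.

The dual Cauchy identity reads $\ctop(E\boxtimes\cQ)=\sum_\lambda s_\lambda(E)\otimes\sigma^\lambda$ on $X\times G(k,n)$. Hence, for any morphism $\phi:T\to G(k,n)$ and any cohomology class $\gamma$ on $T$,
\begin{equation}\label{eq-cauchy}
\int_T\phi^*\nu(E)\cdot\gamma=\int_{X\times T}\ctop(E\boxtimes\phi^*\cQ)\cdot\gamma .
\end{equation}

\subsection{Nef bundles}

\begin{proposition}\label{prop-hodge}
Assume that $X$ is smooth and $E$ is nef. Let $\phi:T\to G(k,n)$ be a morphism from a smooth variety, let $H_1,\dots,H_p$ be nef divisors on $T$, and let $H^\alpha$ be a monomial in them such that $\phi^*\nu(E)H^\alpha$ has dimension $2$. Then the matrix
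$$L_{uv}=\int_T\phi^*\nu(E)\,H^\alpha H_uH_v$$
has nonnegative entries and at most one positive eigenvalue.
\end{proposition}

\begin{proof}
Use \eqref{eq-cauchy} and apply Theorem \ref{thm-RT} to the nef bundle $(E\boxtimes\phi^*\cQ)\oplus\bigoplus_i\OO(H_i)^{\oplus\alpha_i}$ on $X\times T$.
\end{proof}

The conditions in \cite[Question 1.7]{CR} are the special case in which $T$ resolves the span map from a product of Grassmannians and the $H_i$ are the hyperplane classes of the factors. They are imposed there for all large $k$, which we achieve by adding trivial summands to $E$. Thus $\nu(E)$ satisfies these conditions whenever $E$ is nef.

To isolate individual coefficients of $\nu(E)$, we use the rational map from a Schubert variety to a product of projective spaces, as in \cite[\S 4]{CR}.

\begin{lemma}\label{lem-schubert}
Let $\mu$ be a partition in the $k\times(n-k)$ rectangle and put $\mu_0=n-k$. There are a smooth variety $T$, a morphism $\phi:T\to G(k,n)$, and nef divisors $h_1,\dots,h_k$ on $T$ such that
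$$\phi_*(h_1^{\alpha_1}\cdots h_k^{\alpha_k})=\sigma_{\mu+\alpha}\quad\text{whenever } 0\leq\alpha_i\leq\mu_{i-1}-\mu_i \text{ for all } i.$$
\end{lemma}

\begin{proof}
Put $V_i=F_{n-k+i-\mu_i}$, so that $V_0=0$ and $P(V_i/V_{i-1})$ has dimension $\mu_{i-1}-\mu_i$. Let $\Omega\subset\Sigma_\mu$ be the dense open set where $\dim(W\cap V_i)=i$ for all $i$. It is an orbit of the stabilizer of $V_\bullet$, hence smooth. Sending $W$ to the images of the spaces $W\cap V_i$ in $V_i/V_{i-1}$ defines a morphism
$$\rho:\Omega\to\prod_{i=1}^k P(V_i/V_{i-1}).$$
Let $T\to\Sigma_\mu$ be a resolution that is an isomorphism over $\Omega$ and to which $\rho$ extends. Let $h_i$ be the pullback of the hyperplane class of the $i$th factor.

Choose general subspaces $V_{i-1}\subsetneq V_i'\subset V_i$ with $\dim(V_i/V_i')=\alpha_i$. By Kleiman transversality, the preimage of $\prod P(V_i'/V_{i-1})$ in $T$ is reduced, represents $h^\alpha$, and has no component outside $\Omega$. A point $W\in\Omega$ lies in this preimage if and only if $W\cap V_i\subset V_i'$ for all $i$, that is, if and only if $\dim(W\cap V_i')\geq i$ for all $i$. These inequalities define a Schubert variety of class $\sigma_{\mu+\alpha}$. It meets $\Omega$, since both contain the span of any vectors $v_i\in V_i'\setminus V_{i-1}$. The preimage therefore maps birationally onto this Schubert variety.
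\end{proof}

For $\alpha$ as in the lemma with $|\mu|+|\alpha|=r$, we obtain
\begin{equation}\label{eq-coefficient}
s_{\mu+\alpha}[E]=\int_T\phi^*\nu(E)\,h^\alpha=\int_{X\times T}\ctop(E\boxtimes\phi^*\cQ)\,h^\alpha .
\end{equation}

\begin{corollary}\label{cor-ranktwo}
If $E$ is an ample bundle of rank $2$ on a smooth variety, then $\nu(E)$ is realizable over $\QQ$.
\end{corollary}

\begin{proof}
The numbers $a_i=s_{r-i,i}[E]$ for $0\leq i\leq r/2$ are positive by \cite{FL}. By \eqref{eq-coefficient} with $\mu=(\lfloor r/2\rfloor,0)$ and Proposition \ref{prop-hodge}, they form a log concave sequence. Every class in $G(2,n)$ with positive log concave rational coefficients is realizable over $\QQ$ by \cite[Theorem 9.1]{CR}.
\end{proof}

\subsection{Globally generated bundles}

\begin{lemma}\label{lem-gg}
Let $Q$ be a globally generated bundle of rank $e$ on a variety $W$ of dimension $e+d$, and let $A,B,C$ be nef divisors on $W$. Then \eqref{eq-rKT} holds with all four intersection numbers computed against $c_e(Q)$.
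\end{lemma}

\begin{proof}
Choose a surjection $\OO^{N+1}\to Q$ with $N\geq e$, and let $I\subset W\times\PP^N$ be the bundle of lines in its kernel. Then $I$ is irreducible of dimension $d+N$ and has class $c_e(Q\boxtimes\OO(1))$. If $\eta$ is the hyperplane class of $\PP^N$, then $\int_Wc_e(Q)\gamma=\int_I\eta^N\gamma$ for all classes $\gamma$ on $W$.

Let $\theta$ be ample on $I$ and let $\epsilon>0$ be rational. By Bertini's theorem, a multiple of $(\eta+\epsilon\theta)^N$ is the class of an irreducible subvariety of $I$ of dimension $d$. Apply Theorem \ref{thm-rKT} to it and let $\epsilon$ tend to $0$.
\end{proof}

\begin{theorem}\label{thm-gg}
Let $0<j<d$ and let $\mu$ be a partition with $\mu_1-\mu_2\geq d-j$ and $\mu_2-\mu_3\geq j$. Every globally generated bundle $E$ on a variety of dimension $|\mu|+d$ satisfies
$$s_{\mu+(d,0,0)}[E]\cdot s_{\mu+(0,d-j,j)}[E]\ \leq\ \binom dj\, s_{\mu+(d-j,0,j)}[E]\cdot s_{\mu+(j,d-j,0)}[E].$$
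The same inequality holds for the coefficients of any limit of classes realizable over $\QQ$.
\end{theorem}

\begin{proof}
After adding trivial summands, we may assume that the rank of $E$ is at least $3$ and at least the number of parts of $\mu$. The bundle $E\boxtimes\phi^*\cQ$ in \eqref{eq-coefficient} is globally generated. The inequality is then Lemma \ref{lem-gg} with $(A,B,C)=(h_1,h_2,h_3)$.

An irreducible subvariety $Y\subset G(k,n)$ has class $\nu(\cS^*|_Y)$. Since the inequality is homogeneous and closed, the last assertion follows.
\end{proof}

Taking $d=3$, $j=1$ and $\mu=(4,2,1^6)$ gives the inequality in Theorem \ref{thm-intro}.

\section{Construction of a top Chern class that is not realizable}

In this section, we show that Lemma \ref{lem-gg} fails for nef bundles. This is the core of the paper.

\subsection{A nef bundle on a quadric surface}

Let $S=\PP^1\times\PP^1$. We write divisor classes as pairs, with $(p,q)\cdot(p',q')=pq'+qp'$, and we put $f_1=(1,0)$ and $f_2=(0,1)$.

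The next lemma produces nef quotients of bundles that are not nef. Bundles of this kind go back to Gieseker \cite{Gie}. The underlying fact, that a hypersurface can have a larger nef cone than the ambient product of projective spaces, is studied in \cite{Ott}.

\begin{lemma}\label{lem-nef}
Let $f\in\{f_1,f_2\}$, and let $N\geq3$ and $b\geq1$ be integers. Let $D$ and $L$ be divisor classes on $S$, and put $\Gamma=L-(N-1)bf$. Assume that
$$D+bf \text{ is nef},\qquad \Gamma\text{ is ample},\qquad D\cdot\Gamma\geq0 .$$
Then, for very general $x\in H^0(S,\OO(L))^N$, the cokernel of $x:\OO(D-L)\to\OO(D)^N$ is a nef vector bundle of rank $N-1$.
\end{lemma}

\begin{proof}
For nonzero $x=(x_0,\dots,x_{N-1})$, consider the divisor
$$\mathcal H_x=\Big\{\sum z_ix_i=0\Big\}\subset\PP^{N-1}\times S,$$
and let $\zeta$ be the hyperplane class of $\PP^{N-1}$. The class $L$ is very ample and $N\geq3$, so a general $x$ vanishes nowhere. In that case the cokernel is a vector bundle, $\mathcal H_x$ is its bundle of one-dimensional quotients, and the tautological class is $\zeta+D$. If a line bundle is nef on one fiber of a proper family, then it is nef on a very general fiber \cite[Proposition 1.4.14]{Laz}. It therefore suffices to find one nonzero $x$, possibly with zeros, such that $\zeta+D$ is nef on $\mathcal H_x$.

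Let $\beta$ be the equation of an irreducible curve $\Gamma_0$ of class $\Gamma$, let $t_0,t_1$ be a basis of $H^0(\OO(f))$, and put
$$w_i=t_0^{bi}\,t_1^{b(N-1-i)},\qquad x_i=\beta w_i .$$
Then $\mathcal H_x$ is the union of $\PP^{N-1}\times\Gamma_0$ and $\{\sum z_iw_i=0\}$. On the first component, $\zeta+D$ is nef because $D\cdot\Gamma\geq0$.

On $\PP^1$, the map $\OO(1-N)\to\OO^N$ given by all monomials of degree $N-1$ has cokernel $\OO(1)^{N-1}$. Pulling back by $[t_0^b:t_1^b]$, we see that the second component is the bundle of one-dimensional quotients of $\OO(bf)^{N-1}$, with tautological class $\zeta$. Hence $\zeta-bf$ is nef on it, and so is $\zeta+D=(\zeta-bf)+(D+bf)$.
\end{proof}

Now put
$$H=(17,16),\qquad D_1=(51,-3),\qquad D_2=(-4,64).$$
Lemma \ref{lem-nef} applies to $D=D_i$ and $L=H+D_i$ with the following data.
$$\begin{array}{c|ccccccc}
D & N & f & b & L & D+bf & \Gamma & D\cdot\Gamma\\ \hline
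D_1 & 4 & f_2 & 3 & (68,13) & (51,0) & (68,4) & 204-204=0\\
D_2 & 3 & f_1 & 4 & (13,80) & (0,64) & (5,80) & 320-320=0
\end{array}$$
We obtain nowhere vanishing maps $x:\OO(-H)\to\OO(D_1)^4$ and $y:\OO(-H)\to\OO(D_2)^3$ with nef cokernels $E_1$ and $E_2$. Define a bundle $E_0$ of rank $6$ by
\begin{equation}\label{eq-E}
0\to\OO(-H)\xrightarrow{\ (x,y)\ }\OO(D_1)^4\oplus\OO(D_2)^3\to E_0\to0 .
\end{equation}

\begin{proposition}\label{prop-nef}
The bundle $E_0$ is nef.
\end{proposition}

\begin{proof}
There are exact sequences of vector bundles
$$0\to\OO(D_1)^4\to E_0\to E_2\to0,\qquad 0\to\OO(D_2)^3\to E_0\to E_1\to0 .$$
Since $D_1+D_2=(47,61)$ is ample, every curve has positive degree with respect to $D_1$ or $D_2$. On that curve, one of the two sequences exhibits $E_0$ as an extension of nef bundles.
\end{proof}

\subsection{A flag construction}\label{sec-flag}

Let $0\to\cL\to\cV\to\cV/\cL\to0$ be an exact sequence of bundles on a smooth surface, where $\cL$ has rank $1$ and $\cV/\cL$ is nef of rank $e+1$. On $P(\cV/\cL)$, let $\OO(-\tau)$ be the tautological line bundle and let $R\subset\cV$ be its preimage, which has rank $2$. Put
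$$Z_0=P(R),\qquad Q=\cV/R .$$
A point of $Z_0$ is a line $\ell$ in a fiber of $\cV$, together with a plane containing $\ell$ and $\cL$. Thus $Z_0$ is smooth of dimension $e+3$, and $Z_0\to P(\cV)$ is an isomorphism away from the section $P(\cL)$. The bundle $Q$ has rank $e$. It is nef, being a quotient of $\cV/\cL$. We write $\OO(-\xi)\subset R$ for the tautological line bundle on $Z_0$.

\begin{theorem}\label{thm-eightfold}
There are a smooth eightfold $Z$, a nef bundle $Q$ of rank $5$ on $Z$, and basepoint-free divisors $A,B,C$ with $B^3=0$ and $C^2=0$, such that
$$c_5(Q)A^3=1921,\quad c_5(Q)B^2C=2,\quad c_5(Q)A^2C=10,\quad c_5(Q)AB^2=128 .$$
\end{theorem}

Note that $1921\cdot2=3842$, whereas $3\cdot10\cdot128=3840$.

\begin{proof}
Apply the flag construction to \eqref{eq-E}, so that $e=5$ and $\dim Z_0=8$. Write $\langle\gamma\rangle=\int_{Z_0}c_5(Q)\gamma$.

We first compute intersection numbers on $Z_0$. The Chern roots of $R^*$ are $H$ and $\tau$, so $(\xi-H)(\xi-\tau)=0$. Moreover $\tau\, c_5(Q)=-c_6(E_0)=0$, because $E_0$ comes from a surface. Hence
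$$c_5(Q)\,\xi^2=c_5(Q)\,H\xi .$$
On a fiber $\PP^5$ of $P(E_0)\to S$, the class $c_5(Q)$ has degree $1$. For divisors $D,D'$ on $S$, we conclude that
$$\langle\xi DD'\rangle=D\cdot D',\qquad\langle\xi^2D\rangle=H\cdot D,\qquad\langle\xi^3\rangle=H^2 .$$
Put $\xi_i=\xi+D_i$. Since $H^2=544$, $H\cdot D_1=765$ and $D_1^2=-306$, we get
\begin{equation}\label{eq-numbers}
\begin{aligned}
\langle\xi_1^3\rangle&=H^2+3H\cdot D_1+3D_1^2=1921,\\
\langle\xi_1^2f_1\rangle&=(H+2D_1)\cdot f_1=10,\\
\langle\xi_1\xi_2f_2\rangle&=(H+D_1+D_2)\cdot f_2=64,\\
\langle\xi_2f_1f_2\rangle&=1 .
\end{aligned}
\end{equation}

Next we show that $\xi_1$ and $\xi_2$ move with small base loci. The projection $\OO(-\xi)\subset\cV\to\OO(D_1)^4$ gives four sections of $\OO(\xi_1)$. Their common zero locus $\Delta_1$ is given by $\ell\subset\OO(D_2)^3$. Such a line $\ell$ differs from $\cL$, because $x$ vanishes nowhere. Hence $\Delta_1\cong S\times\PP^2$ has dimension $4$.

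Similarly, projecting onto two of the three summands $\OO(D_2)$ gives two sections of $\OO(\xi_2)$. Their common zero locus $\Delta_2$ is given by $\ell\subset\OO(D_1)^4\oplus\OO(D_2)$. The part of $\Delta_2$ where $\ell\neq\cL$ has dimension $6$. The part where $\ell=\cL$ is a $\PP^5$-bundle over the common zeros of two components of $y$, which form a proper closed subset of $S$. Hence $\Delta_2$ has codimension at least $2$.

Let $\pi:Z\to Z_0$ be a birational morphism, with $Z$ smooth, that resolves both linear systems. Then
$$\pi^*\xi_1=A+G_1,\qquad\pi^*\xi_2=B_0+G_2,$$
where $G_i$ is supported over $\Delta_i$, the divisor $A$ is the pullback of a hyperplane under a morphism $Z\to\PP^3$, and $B_0$ is the pullback of a point under a morphism $Z\to\PP^1$.

The product of $G_1$ with any two divisors is a $5$-dimensional cycle supported over $\Delta_1$, so its pushforward by $\pi$ is zero. Also $\pi_*G_2=0$. By the projection formula,
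\begin{align*}
\pi_*(A^3)&=\xi_1^3, & \pi_*(A^2f_1)&=\xi_1^2f_1,\\
\pi_*(AB_0f_2)&=\xi_1\xi_2f_2, & \pi_*(B_0f_1f_2)&=\xi_2f_1f_2 .
\end{align*}
Finally, pull $Q$ back to $Z$ and put $B=B_0+f_2$ and $C=f_1$. Since $B_0^2=f_1^2=f_2^2=0$, we have $B^2=2B_0f_2$, $B^3=0$ and $C^2=0$. The four numbers in the statement now follow from \eqref{eq-numbers}.
\end{proof}

\begin{remark}
The example was designed as follows. A nowhere vanishing section of $E_0$ would cut out a threefold $P(R)\to S$ of class $c_5(Q)$, with $R^*$ an extension of $\OO(H)$ by $\OO$. By Kodaira vanishing such an extension splits, and the splitting limits how negative a nef twist of $R^*$ can be. The class $c_5(Q)$ exists although the section does not, and it has the intersection numbers of a nonsplit extension.
\end{remark}

\begin{corollary}\label{cor-ctop}
There is an ample bundle $Q$ of rank $5$ on a smooth eightfold that satisfies the inequality in Theorem \ref{thm-intro3}. In particular, $c_5(Q)$ is not a limit of positive multiples of classes of irreducible subvarieties.
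\end{corollary}

\begin{proof}
Apply Lemma \ref{lem-ample} to the bundle of Theorem \ref{thm-eightfold}, and pull back $A$, $B$ and $C$. The strict inequality persists for large $N$. The last assertion follows from Theorem \ref{thm-rKT}.
\end{proof}

\section{Ample bundles whose Chern numbers are not realizable}

In this section, we turn the intersection numbers of Theorem \ref{thm-eightfold} into Chern numbers of a single bundle.

\begin{proposition}\label{prop-encode}
Let $Z$ be a smooth variety of dimension $e+d$, let $Q$ be a nef bundle of rank $e$, and let $M_1,M_2,M_3$ be nef divisors on $Z$. Let $\mu=(\mu_1,\mu_2,\mu_3,1^e)$ with $\mu_1\geq\mu_2\geq\mu_3\geq1$. There are a smooth variety $Y$ of dimension $|\mu|+d$ and nef bundles $E_t$ of rank $e+3$ on $Y$, indexed by positive integers $t$, with the following property. If $\alpha=(\alpha_1,\alpha_2,\alpha_3)$ has sum $d$ and $\lambda=\mu+\alpha$ is a partition, then
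$$\lim_{t\to\infty}\ t^{-(3\lambda_1+2\lambda_2+\lambda_3)}\,s_\lambda[E_t]=\int_Zc_e(Q)M_1^{\alpha_1}M_2^{\alpha_2}M_3^{\alpha_3}.$$
\end{proposition}

\begin{proof}
Let $Y_i\to Z$ be the bundle of one-dimensional quotients of $\OO(M_i)\oplus\OO^{\mu_i}$. Its tautological class $\eta_i$ is nef, and $\eta_i^{\mu_i+a}$ pushes forward to $M_i^a$ for $a\geq0$. Put $Y=Y_1\times_ZY_2\times_ZY_3$ and
$$E_t=\OO(t^3\eta_1)\oplus\OO(t^2\eta_2)\oplus\OO(t\eta_3)\oplus Q .$$

Expand $s_\lambda(E_t)$ as a sum over semistandard tableaux of shape $\lambda$. The letters $1,2,3$ stand for the three line bundles, and the letters $4,\dots,e+3$ for the Chern roots of $Q$. If the letter $i$ occurs $\beta_i$ times, the exponent of $t$ is
$$\beta_1+(\beta_1+\beta_2)+(\beta_1+\beta_2+\beta_3).$$
The letters that are at most $i$ lie in the first $i$ rows. So this exponent is at most $3\lambda_1+2\lambda_2+\lambda_3$, with equality only if the $i$th row is filled with the letter $i$ for $i=1,2,3$. The remaining column of length $e$ must then contain $4,\dots,e+3$. The coefficient of this power of $t$ in $s_\lambda(E_t)$ is therefore $\eta_1^{\lambda_1}\eta_2^{\lambda_2}\eta_3^{\lambda_3}c_e(Q)$. Pushing forward to $Z$ gives the result.
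\end{proof}

For $m\geq1$ and $p\geq0$, put $\mu=(3m+1+p,\,m+1,\,1^{5m+1})$. For a bundle $E$ on a variety of dimension $12m+3+p$, define
$$\kappa(E)=\binom{3m}{m}^{-1}\frac{s_{\mu+(3m,0,0)}[E]\cdot s_{\mu+(0,2m,m)}[E]}{s_{\mu+(2m,0,m)}[E]\cdot s_{\mu+(m,2m,0)}[E]}$$
whenever the denominator is positive. Theorem \ref{thm-gg}, with $d=3m$ and $j=m$, says that $\kappa(E)\leq1$ if $E$ is globally generated.

\begin{theorem}\label{thm-main}
Let $m\geq1$, $p\geq0$ and $k\geq5m+3$. For every $c<(1921/1920)^m$, there is an ample bundle $E$ of rank $k$ on a smooth variety of dimension $12m+3+p$ with $\kappa(E)>c$.
\end{theorem}

\begin{proof}
Let $Z,Q,A,B,C$ be as in Theorem \ref{thm-eightfold}. On $Z^m$, use a subscript $i$ for pullbacks from the $i$th factor, and put
$$\mathbf Q=\bigoplus Q_i,\qquad\mathbf A=\sum A_i,\qquad\mathbf B=\sum B_i,\qquad\mathbf C=\sum C_i .$$
A monomial pairs nontrivially with $c_{5m}(\mathbf Q)$ only if it has degree $3$ on each factor. Since $B_i^3=C_i^2=0$, we have $\mathbf B^{2m}=\frac{(2m)!}{2^m}\prod B_i^2$ and $\mathbf C^m=m!\prod C_i$. With $q=(2m)!\,m!/2^m$, the intersection numbers against $c_{5m}(\mathbf Q)$ are therefore
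\begin{align*}
\mathbf A^{3m}&=\frac{(3m)!}{6^m}\,1921^m, & \mathbf B^{2m}\mathbf C^m&=q\,2^m,\\
\mathbf A^{2m}\mathbf C^m&=q\,10^m, & \mathbf A^m\mathbf B^{2m}&=q\,128^m .
\end{align*}
The product of the first two, divided by the product of the last two, is $\binom{3m}{m}(1921/1920)^m$.

Apply Proposition \ref{prop-encode} to $\mathbf Q$ and $(M_1,M_2,M_3)=(\mathbf A,\mathbf B,\mathbf C)$. The two partitions in the numerator of $\kappa$ have the same sum as the two in the denominator, so the powers of $t$ cancel, and
$$\lim_{t\to\infty}\kappa(E_t)=(1921/1920)^m .$$
Fix $t$ with $\kappa(E_t)>c$, and add trivial summands to $E_t$ until its rank is $k$. By Lemma \ref{lem-ample}, there is an ample bundle $E$ of rank $k$ on a smooth finite cover of $Y$ with $\kappa(E)>c$.
\end{proof}

The case $m=1$, $p=0$, $k=8$ and $c=1$ completes the proof of Theorem \ref{thm-intro}.

\begin{corollary}\label{cor-all}
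For all $k\geq8$ and $r\geq15$, there is an ample bundle $E$ of rank $k$ on a smooth $r$-fold such that $\nu(E)$ satisfies the conditions of \cite[Question 1.7]{CR} and is not a limit of classes realizable over $\QQ$.
\end{corollary}

\begin{proof}
Take $m=1$, $p=r-15$ and $c=1$ in Theorem \ref{thm-main}, and apply Proposition \ref{prop-hodge} and Theorem \ref{thm-gg}.
\end{proof}

\begin{corollary}\label{cor-unbounded}
For every $R>1$, there is an ample bundle $E$ on a smooth variety such that no class $\sum a_\lambda\sigma^\lambda$ with $R^{-1}s_\lambda[E]\leq a_\lambda\leq R\,s_\lambda[E]$ for all $\lambda$ is realizable over $\QQ$.
\end{corollary}

\begin{proof}
For large $m$, Theorem \ref{thm-main} gives an ample bundle with $\kappa(E)>R^4$. Every class in the stated range then violates Theorem \ref{thm-gg}.
\end{proof}

\section{Nonrepresentable matroids from nef bundles}

In this section, we apply the flag construction of \S\ref{sec-flag} to a different bundle and prove Theorem \ref{thm-intro4}.

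Let $\ell_1,\dots,\ell_n$ be distinct lines in $\PP^2$, not all concurrent. We use the same symbols for their equations. Let $\mathcal P$ be any subset of the set of points that lie on at least three of the lines. Define a matroid $M$ of rank $3$ on $\{1,\dots,n\}$ by declaring a triple to be dependent if the three lines pass through a point of $\mathcal P$. Concurrences outside $\mathcal P$ are ignored, so $M$ need not be representable. Omitting one point of the Pappus or the Desargues configuration gives the non-Pappus or the non-Desargues matroid.

\begin{theorem}\label{thm-matroid}
There are a smooth variety $Z$ of dimension $n+2$, a nef bundle $Q$ of rank $n-1$, and morphisms $g_1,\dots,g_n:Z\to\PP^1$ with fiber classes $F_1,\dots,F_n$, such that
$$\int_Zc_{n-1}(Q)F_iF_jF_k=\begin{cases}1&\text{if $\{i,j,k\}$ is a basis of $M$,}\\0&\text{otherwise.}\end{cases}$$
\end{theorem}

\begin{proof}
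Let $S$ now be the blowup of $\PP^2$ along $\mathcal P$, with exceptional curves $e_p$, and let $H$ be the pullback of the class of a line. For a nonempty set $I\subset\{1,\dots,n\}$, let $\cE_I\subset\OO(H)^I$ be the sheaf of tuples $(u_i)_{i\in I}$ such that $u_i=u_j$ along $e_p$ whenever $p\in\ell_i\cap\ell_j\cap\mathcal P$. Put $\cE=\cE_{\{1,\dots,n\}}$.

Suppose that $m_p$ of the lines indexed by $I$ pass through $p$. If $m_p\geq1$, choose one of them, say $\ell_j$, and replace $u_i$ by $u_i-u_j$ for the others. This gives an isomorphism
\begin{equation}\label{eq-local}
\cE_I\cong\OO(H)^{|I|-m_p+1}\oplus\OO(H-e_p)^{m_p-1}
\end{equation}
near $e_p$. It follows that $\cE_I$ is locally free, that the projection $\cE\to\cE_I$ is surjective, and that the diagonal $\cL=\OO(H)$ is a subbundle of $\cE_I$. The tuple $v_i$ with $i$th entry $\ell_i$ and all other entries zero is a global section of $\cE$.

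We claim that $\cE$ is nef. It is nef on each $e_p$ by \eqref{eq-local}. On the strict transform of $\ell_i$, the kernel of $\cE\to\cE_{\{i\}}=\OO(H)$ is generically generated by the $v_j$ with $j\neq i$, so $\cE$ is an extension of nef bundles there. On every other curve, $v_1,\dots,v_n$ generically generate $\cE$. This proves the claim.

Apply the flag construction to $\cL\subset\cV=\cE\oplus\OO$. We obtain $Z_0$ of dimension $n+2$ and a nef bundle $Q$ of rank $n-1$. Write a point of $P(\cV)$ as $[u:z]$ and put $g_i=u_i/(z\ell_i)$. Let $S^\circ$ be the complement of the lines in $\PP^2$, and let $U\subset Z_0$ be the open set over $S^\circ$ where $z\neq0$. The functions $g_i$ identify $U$ with $S^\circ\times\mathbb A^n$. Let $Z\to Z_0$ be a birational morphism, with $Z$ smooth, that is an isomorphism over $U$ and resolves all the $g_i$. Since $F_i^2=0$, it suffices to consider three distinct indices $I=\{i,j,k\}$.

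Choose a general $c\in\CC^I$, and let $K$ be the kernel of the surjection
$$\cV\to\cE_I,\qquad(u,z)\mapsto(u_a-zc_a\ell_a)_{a\in I}.$$
The subbundles $K$ and $\cL$ meet trivially in every fiber, so $P(K)$ is a subvariety of $Z_0$. It is the closure of $U\cap\{g_a=c_a\text{ for }a\in I\}$. The fiber of $(g_a)_{a\in I}:Z\to(\PP^1)^3$ over the general point $c$ is reduced and has no component outside $U$. Hence $F_iF_jF_k$ pushes forward to $[P(K)]$.

On $P(K)$ there is an exact sequence
$$0\to K/\OO(-\xi)\to Q\to\cE_I/\cL\to0 .$$
The top Chern class of $K/\OO(-\xi)$ has degree $1$ on the fibers of $P(K)\to S$. Therefore
$$\int_Zc_{n-1}(Q)F_iF_jF_k=\int_Sc_2(\cE_I/\cL).$$
The bundle $\cE_I/\cL$ is a subsheaf of $\OO(H)^2$ with quotient $\bigoplus\OO_{e_p}^{m_p-1}$, where the sum is over the points with $m_p\geq2$. Its total Chern class is thus $(1+H)^2\prod(1-e_p)^{m_p-1}$, and its second Chern number is $1-\#\{p\in\mathcal P\mid m_p=3\}$. This is $1$ if $I$ is a basis of $M$ and $0$ otherwise.
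\end{proof}

\begin{remark}
If $Q$ is globally generated, the conclusion of Theorem \ref{thm-matroid} forces $M$ to be representable over $\CC$. Indeed, let $I\subset Z\times\PP^N$ be the irreducible variety in the proof of Lemma \ref{lem-gg}. The integrals in the theorem are the degrees of the maps $I\to(\PP^1)^3\times\PP^N$. So the differentials of the $g_i$ along the fiber of $I\to\PP^N$, at a general point, represent $M$. The non-Pappus matroid is not representable over any field, and the non-Desargues matroid is not even algebraic over any field \cite{Lin}.
\end{remark}

\end{document}
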